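# Which Lie groups embed quasi-isometrically into $L_1$?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which connected Lie groups embed quasi-isometrically into an $L_1$ space, answering a question of Tessera. The criterion is algebraic, and it also covers polycyclic groups. Simple groups of rank at least two and their lattices, such as $\mathrm{SL}_3(\mathbb Z)$, do not embed: their balls of radius $R$ have $L_1$ distortion of order exactly $\sqrt{\log R}$. Our embeddings use the evolution of monotone cuts that Sidiropoulos introduced for non-positively curved planar metrics.

## 1. Introduction

In 2006 Tessera [Tes] asked: *which connected Lie groups quasi-isometrically embed into some $L_1$-space?*

### Previous results

* Simple Lie groups of rank one embed into finite products of trees, and hence into $L_1$ [BS, BDS]. Cheeger and Kleiner [CK3] proved that metric spaces of Lipschitz dimension one embed into $L_1$.
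* The Heisenberg group does not embed [CK1]. Eriksson-Bique, Gartland, Le Donne, Naples and Nicolussi-Golo [EGLNN] settled the nilpotent case: a simply connected nilpotent Lie group embeds if and only if it is abelian.
* Connected Lie groups and higher rank lattices almost embed. They have large-scale Lipschitz maps to Hilbert space, and hence to $L_1$, with any compression function satisfying (2) below [Tes, Gal].
* Higher rank lattices have uniformly Lipschitz actions on $\ell_1$ with compression exponent $1$ [GVZ]. Lattices in higher rank simple groups are not coarse median [Hae], but that does not exclude an embedding into $L_1$.

To the best of my knowledge, the question was open for general solvable groups and for every simple group of rank at least two.

### New results

A Lie group is *triangulable* if it is simply connected and solvable and all eigenvalues of its adjoint representation are real. Every connected Lie group is quasi-isometric to a triangulable one [Cor]. So is every polycyclic group, since it is virtually a cocompact lattice in a connected solvable Lie group [Rag]. It therefore suffices to treat triangulable groups.

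Let $G$ be triangulable, with Lie algebra $\mathfrak g$ and a Cartan subalgebra $\mathfrak h$. Write $\mathfrak g=\bigoplus_{\alpha\in\mathfrak h^*}\mathfrak g_\alpha$ for the decomposition into generalized weight spaces, so that $\mathfrak g_0=\mathfrak h$. For a line $\ell\subset\mathfrak h^*$ through the origin, let $\mathfrak e_\ell$ be the ideal generated by the spaces $\mathfrak g_\alpha$ with $\alpha\in\ell\setminus\{0\}$.

**Theorem A.** *A triangulable Lie group $G$ embeds quasi-isometrically into $L_1$ if and only if $[\mathfrak g,\mathfrak g]$ is the direct sum of the ideals $\mathfrak e_\ell$:*
$$[\mathfrak g,\mathfrak g]=\bigoplus_\ell \mathfrak e_\ell .\tag{1}$$

Here are three examples, with diagonal actions on Heisenberg groups.

| Group | Weights on the Heisenberg algebra | Embeds? |
|---|---|---|
| $\mathrm{Heis}_3\rtimes\mathbb R$ | $\alpha,-\alpha,0$ | yes |
| $\mathrm{Heis}_3\rtimes\mathbb R^2$ | $\alpha,\beta,\alpha+\beta$ | no |
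| $\mathrm{Heis}_5\rtimes\mathbb R^2$ | $\pm\alpha,\pm\beta,0$ | no |

For simple groups we obtain sharp bounds over every local field.

**Theorem B.** *Let $\Bbbk$ be a local field, and let $G$ be the group of $\Bbbk$-points of a connected almost $\Bbbk$-simple algebraic group of $\Bbbk$-rank at least $2$. Let $\Lambda$ be $G$ or a lattice in $G$, with a word metric $d_\Lambda$.*

*(a) Let $\rho:[1,\infty)\to[0,\infty)$ be nondecreasing. There is a Lipschitz map $f:\Lambda\to L_1$ with $\|f(x)-f(y)\|_1\ge\rho(d_\Lambda(x,y))$ for all $x\ne y$ if and only if*
$$\int_1^\infty\Big(\frac{\rho(t)}t\Big)^2\frac{dt}t<\infty.\tag{2}$$

*(b) For $R\ge2$, the least distortion of an embedding into $L_1$ of the ball of radius $R$ in $\Lambda$ is comparable to $\sqrt{\log R}$.*

The new parts of Theorem B are the necessity of (2) and the lower bound in (b). They have the following consequences.

* A symmetric space of noncompact type embeds quasi-isometrically into $L_1$ exactly when all its irreducible factors have rank one. In particular, Sidiropoulos's theorem for non-positively curved surfaces [Sid] fails for the Hadamard manifold $\mathrm{SL}_3(\mathbb R)/\mathrm{SO}(3)$.
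* No $\Lambda$ as in Theorem B embeds quasi-isometrically into a finite product of trees or hyperbolic groups, a CAT(0) cube complex with its combinatorial metric, or a mapping class group. Indeed, all of these embed quasi-isometrically into $L_1$ (see [BDS, Hum]).
* For these lattices, the compression exponent $1$ of [GVZ] is not attained.

### Method

Sidiropoulos [Sid] starts with a random level cut of a height function and modifies it at geometrically decreasing scales. Each modification keeps the height of the cut along every ray uniformly distributed, so distortion does not accumulate. Lemma 1 removes planarity from this construction and allows summable errors. It gives the positive half of Theorem A. Related constructions appear in [LR, CK3].

For the negative half, we show that on most flats and at most scales the cuts of any Lipschitz map are nearly half-spaces. The reduction to monotone cuts goes back to [LR, CK2], and was applied to glued planes in [LSi]. We prove a sharp quantitative form of it. We then show that when (1) fails, group relations glue flats together in patterns that half-spaces cannot separate.

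### Conventions

Groups carry word lengths $|g|$ and left-invariant word metrics with respect to compact symmetric generating sets. The symbol $L_1$ stands for $L_1$ of an arbitrary measure space. Hilbert spaces embed isometrically into $L_1$, and ultraproducts of $L_1$ spaces are $L_1$ spaces [BeL]. In particular, a space embeds quasi-isometrically into $L_1$ if its finite subsets do so with uniform constants. The letters $c,C$ denote positive constants that may change from line to line.

## 2. Evolution of cuts

A *$k$-interval* is a set of $3^k$ consecutive integers. If $P$ is a partition, $P(x)$ denotes the part containing $x$.

**Lemma 1.** *Let $X$ be a finite graph, and let $h:X\to\mathbb Z$ change by at most $1$ along each edge. Suppose that for every $k\ge1$ and every $k$-interval $I$ we are given a random partition $P_I$ of $X$ such that*
$$\Pr[P_I(x)\ne P_I(y)]\le\varepsilon_k\quad\text{whenever $xy$ is an edge and }\operatorname{dist}(h(x),I)\le1 .$$
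*Then for every $K\ge2$ there is $f:X\to L_1$ with the following properties.*

*(a) For every edge $xy$, we have $\|f(x)-f(y)\|_1\le1+\sum_{k\ge1}(3^k+2)\varepsilon_k$.*

*(b) Suppose that $2\le k\le K$, that $|h(x)-h(y)|\le3^{k-2}$, and that $P_I(x)\ne P_I(y)$ almost surely for every $k$-interval $I$. Then $\|f(x)-f(y)\|_1\ge3^{k-3}$.*

*Proof.* Take the partitions to be independent. For each interval $I$ and each $A\subset X$, take a further independent variable $\xi(I,A)$, uniform in $\{\text{lower},\text{middle},\text{upper}\}$. Let $\mu$ be the product of this probability measure with counting measure on the choice of a $K$-interval $I_K$.

Put $I_K(x)=I_K$ for all $x$. If $I_k(x)=I$, let $I_{k-1}(x)$ be the third of $I$ selected by $\xi(I,P_I(x))$. Write $I_0(x)=\{\tau(x)\}$, and define the cut
$$\Sigma=\{x\in X:h(x)\le\tau(x)\}.$$
Fix $x_0$ and put $f(x)=\mathbf 1_\Sigma(x)-\mathbf 1_\Sigma(x_0)$. This vanishes for all but finitely many $I_K$, so it lies in $L_1(\mu)$. The distance $\|f(x)-f(y)\|_1$ is the measure of the event that $\Sigma$ separates $x$ from $y$.

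The intervals $I_k(\cdot)$ depend only on $I_K$ and on the variables of levels greater than $k$. Each $(k-1)$-interval is a third of exactly three $k$-intervals. Downward induction therefore gives
$$\mu[I_k(x)=I]=1\qquad\text{for every $x$ and every $k$-interval $I$, }0\le k\le K.\tag{3}$$

(a) Suppose that $\Sigma$ separates an edge $xy$. If $\tau(x)=\tau(y)$, then $\tau(x)=\min(h(x),h(y))$. By (3), this case has measure at most $1$.

Otherwise there is $k\ge1$ with $I_k(x)=I_k(y)=I$ and $I_{k-1}(x)\ne I_{k-1}(y)$. Then $P_I(x)\ne P_I(y)$. Since $\tau(x),\tau(y)\in I$, separation also forces $\operatorname{dist}(h(x),I)\le1$. There are $3^k+2$ such intervals, and by (3) each contributes at most $\varepsilon_k$.

(b) At least $2\cdot3^{k-2}$ of the $k$-intervals $I$ contain both $h(x)$ and $h(y)$ in their middle third. Fix one, and condition on a history down to level $k$ in which $I_k(x)=I$. If $x$ now selects the upper third, then $x\in\Sigma$. If it selects the lower third, then $x\notin\Sigma$.

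If $I_k(y)=I$, the same is true of $y$, and the two selections are independent. So the points are separated with probability at least $2/9$.

If $I_k(y)\ne I$, then $I_k(y)$ is disjoint from $I$ and does not contain $h(y)$. Whether $y\in\Sigma$ is then already determined, and the points are separated with probability at least $1/3$.

By (3), the total measure is at least $\frac29\cdot2\cdot3^{k-2}\ge3^{k-3}$. ∎

## 3. Condition (1) is sufficient

### 3.1. Geometry of triangulable groups

Let $G$ be triangulable. Its exponential map is a diffeomorphism. Fix a Euclidean norm on $\mathfrak g$, and put $\mathfrak e=\sum_\ell\mathfrak e_\ell$.

We have $[\mathfrak h,\mathfrak g_\alpha]=\mathfrak g_\alpha$ for $\alpha\ne0$, and $\mathfrak g/\mathfrak e$ is a quotient of the nilpotent algebra $\mathfrak h$. Hence $\mathfrak e$ is the intersection of the lower central series of $\mathfrak g$. The simply connected nilpotent group $E=\exp\mathfrak e$ is the *exponential radical* of $G$.

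Give $E$ a left-invariant Riemannian metric $d_E$, and write $|n|_E=d_E(1,n)$. By the theorem of Guivarc'h and Osin [Osi] (see also [Cor]), $E$ is strictly exponentially distorted:
$$1+|\exp X|\asymp\log(2+|\exp X|_E)\asymp\log(2+\|X\|)\qquad(X\in\mathfrak e).\tag{4}$$

Now assume that $\mathfrak e=[\mathfrak g,\mathfrak g]$. Choose a linear complement $\mathfrak a$ to $\mathfrak h\cap\mathfrak e$ in $\mathfrak h$. Let $\pi:G\to G/E\cong\mathfrak a$ be the quotient homomorphism, and put $\sigma(v)=\exp v$ for $v\in\mathfrak a$. Elements of $\mathfrak e$ are ad-nilpotent, so the weights vanish on $\mathfrak h\cap\mathfrak e$. We regard them as linear forms on $\mathfrak a$.

We need three estimates. First, $\operatorname{ad}v-\alpha(v)$ is nilpotent on $\mathfrak g_\alpha$, so
$$(2+\|v\|)^{-C}\le\frac{\|\operatorname{Ad}(\sigma(v)^{-1})X\|}{e^{-\alpha(v)}\|X\|}\le(2+\|v\|)^{C}\qquad(0\ne X\in\mathfrak g_\alpha).\tag{5}$$
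Second, the Baker–Campbell–Hausdorff formula in $\mathfrak h$ shows that $\sigma(u)\sigma(v)\sigma(u+v)^{-1}$ and $\sigma(u+v)^{-1}\sigma(u)\sigma(v)$ both have the form
$$\exp Y,\qquad Y\in\mathfrak h\cap\mathfrak e,\quad\|Y\|\le(2+\|u\|+\|v\|)^C.\tag{6}$$
Third, $\pi$ is Lipschitz and $|\sigma(v)|\le C(1+\|v\|)$. Together with (4), this gives
$$1+|\exp(X)\sigma(v)|\asymp\|v\|+\log(2+\|X\|)\qquad(X\in\mathfrak e,\ v\in\mathfrak a).\tag{7}$$

### 3.2. Reduction to collinear weights

Assume (1). If $\mathfrak e=0$, then $G$ is abelian and there is nothing to prove. Otherwise, for each $\ell$ with $\mathfrak e_\ell\ne0$, put
$$G_\ell=G\big/\exp\Big(\bigoplus_{\ell'\ne\ell}\mathfrak e_{\ell'}\Big).$$
This group is triangulable, and the image of $\mathfrak h$ is a Cartan subalgebra. Its weights lie in $\ell$. Its exponential radical is its derived group, with quotient $\mathfrak a$.

Since the sum in (1) is direct, applying (7) in $G$ and in each $G_\ell$ shows that $G\to\prod_\ell G_\ell$ is a quasi-isometric embedding. We may therefore assume that all weights of $G$ are multiples of one form $\alpha$.

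### 3.3. The embedding

Rescale $\alpha$ so that $|\alpha\circ\pi|\le1$ on the generating set, and put $h(g)=\lfloor\alpha(\pi(g))\rfloor$. Let $X_0\subset G$ be finite, and let $X$ be a finite set containing a word geodesic between each pair of points of $X_0$. Join two points of $X$ by an edge when they are at distance $1$.

For a $k$-interval $I$, put $r=3^k$ and construct $P_I$ as follows. Partition $\mathfrak a$ by a uniformly shifted grid of cubes of side $r^2$. For each cube $Q$, let
$$X_{I,Q}=\{g\in X:\pi(g)\in Q,\ \operatorname{dist}(h(g),I)\le2\}.$$
Points in none of these sets become singletons. We subdivide each nonempty $X_{I,Q}$ further.

Choose $b\in X_{I,Q}$. For $g\in X_{I,Q}$ write $b^{-1}g=n\sigma(v)$, with $n=n(g)\in E$ and $v\in\mathfrak a$. Then $\|v\|\le Cr^2$ and $|\alpha(v)|\le Cr$. By (5), conjugation by $\sigma(v)$ is $e^{Cr}$-bi-Lipschitz on $(E,d_E)$.

Let $g'\in X_{I,Q}$ have coordinates $n',v'$, and put
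$$m=g^{-1}g'\,\sigma(v'-v)^{-1}=\big(\sigma(v)^{-1}n^{-1}n'\sigma(v)\big)\cdot\big(\sigma(-v)\sigma(v')\sigma(v'-v)^{-1}\big)\in E .$$
By (6), the second factor has $E$-length at most polynomial in $r$. Hence
$$e^{-Cr}\le\frac{1+|m|_E}{1+d_E(n,n')}\le e^{Cr}.\tag{8}$$
If $gg'$ is an edge, then $m$ lies in a fixed compact subset of $E$. In that case $d_E(n,n')\le e^{C_1r}$ for a constant $C_1$.

The space $(E,d_E)$ is doubling, because $E$ is nilpotent. For every $\Delta>0$, a finite subset of a doubling space has a random partition into sets of diameter at most $\Delta$ that separates points at distance $t$ with probability at most $Ct/\Delta$ [GKL, LN]. Apply this to the points $n(g)$ with $\Delta=r^2e^{C_1r}$, and pull the partition back to $X_{I,Q}$. This defines $P_I$.

Consider an edge $gg'$ with $\operatorname{dist}(h(g),I)\le1$. The grid separates it with probability $O(r^{-2})$, and so does the subdivision. Thus Lemma 1 applies with $\varepsilon_k=C9^{-k}$. It gives a map $f$ whose Lipschitz constant on $X_0$ is bounded independently of $X_0$ and $K$. We take $K$ large in terms of $X_0$.

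If $g,g'$ lie in the same part of $P_I$, then (8) and (4) give $|m|\le Cr$. Hence, for a constant $C_2$,
$$d_G(g,g')\le C_2\big(r+\|\pi(g)-\pi(g')\|\big).\tag{9}$$

Now let $g,g'\in X_0$ have distance $D\ge27C_2$. Let $r=3^k$ be the largest power of $3$ not exceeding $D/(3C_2)$, so that $k\ge2$ and $r\asymp D$. Fix $c\in(0,1]$ with $c\|\alpha\|\le1/9$. Suppose that $\|\pi(g)-\pi(g')\|\le cr$. Then $|h(g)-h(g')|\le3^{k-2}$, and by (9) every $P_I$ of level $k$ separates $g$ from $g'$. Lemma 1(b) gives $\|f(g)-f(g')\|_1\ge r/27$.

So either $\pi$ or $f$ separates $g$ from $g'$ by a constant multiple of $D$. Thus $\pi\oplus f$ embeds $X_0$ quasi-isometrically with uniform constants, and $G$ embeds into $L_1$. ∎

## 4. Cuts are close to half-spaces at most scales

From now on, subsets of $\mathbb R^d$ are identified if they differ by a null set. We count $\emptyset$ and $\mathbb R^d$ as *trivial half-spaces*. We write $B(w,r)$ for Euclidean balls, and $B_r=B(0,r)$.

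Let $f:\mathbb Z^d\to L_1(\Omega,\nu)$ be Lipschitz. Extend it to $\mathbb R^d$ by $f(v)=f(\lfloor v\rfloor)$, rounding each coordinate down. Only countably many functions are involved, so we may assume that $\nu$ is $\sigma$-finite. For $(\omega,t)\in\Omega\times\mathbb R$, the *level set*
$$A=A(\omega,t)=\{v\in\mathbb R^d:f(v)(\omega)>t\}$$
is a union of unit cubes. With $\mu=\nu\times\text{Lebesgue}$, we have
$$\|f(v)-f(v')\|_1=\int|\mathbf 1_A(v)-\mathbf 1_A(v')|\,d\mu.\tag{10}$$
Define
$$\theta_f(w,r)=r^{-d-1}\int\inf_H\operatorname{vol}\big((A\triangle H)\cap B(w,r)\big)\,d\mu,$$
where $H$ ranges over half-spaces. A countable dense family of half-spaces gives the same infimum, so the integrand is measurable.

**Proposition 2.** *Let $f$ be $1$-Lipschitz on $\mathbb Z^d$. Then $\theta_f(w,r)\le C_d$ for all $r\ge1$. Moreover, for $R=2^n$ with $n\ge2$,*
$$R^{-d}\sum_{w\in\mathbb Z^d\cap[0,R)^d}\ \sum_{k=0}^{n-2}\theta_f(w,2^k)^2\le C_d .$$

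*Proof.* We use the semigroup interpolation of Bakry and Ledoux [BaL]. Let $\gamma_{p,r}$ be the Gaussian measure with mean $p$ and covariance $r^2\mathrm{Id}$, and put $\gamma=\gamma_{0,1}$. Let $\varphi$ and $\Phi$ be the standard normal density and distribution function. The function $\psi=\varphi\circ\Phi^{-1}$ satisfies $\psi'=-\Phi^{-1}$ and $\psi''=-1/\psi$.

For a level set $A$, define the following functions of $(p,r)$:
$$u=\gamma_{p,r}(A),\qquad U=\psi(u),\qquad a=\inf_H\gamma_{p,r}(A\triangle H),$$
$$b=r\nabla_pu=\int y\,\mathbf 1_A(p+ry)\,d\gamma(y).$$
If $A$ is trivial, then $U$, $a$ and $b$ vanish. Otherwise $0<u<1$.

*Step 1.* We claim that
$$a^2\le8U(U-\|b\|).\tag{11}$$
By rescaling and complementing, assume that $p=0$, $r=1$ and $u\le1/2$. Choose a unit vector $e$ with $b\cdot e=\|b\|$. Choose $s\ge0$ so that $H=\{y:y\cdot e>s\}$ has measure $u$. Then $\int_Hy\cdot e\,d\gamma=\varphi(s)=U$, and so
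$$U-\|b\|=\int(y\cdot e-s)(\mathbf 1_H-\mathbf 1_A)\,d\gamma\ge\int_{H\setminus A}(y\cdot e-s)\,d\gamma .$$
We have $\gamma(H\setminus A)=\frac12\gamma(H\triangle A)\ge a/2$. The density of $y\cdot e$ on $(s,\infty)$ is at most $U$. Hence the last integral is at least $(a/2)^2/(2U)$, which proves (11).

*Step 2.* We claim that
$$\int U(p,r)\,d\mu\le2dr\qquad(r\ge1).\tag{12}$$
By the Gaussian isoperimetric inequality, $U$ is at most $r$ times the integral of the density of $\gamma_{p,r}$ over $\partial A$. By (10), each face of the unit grid lies in $\partial A$ on a set of $\mu$-measure at most $1$. Integrating the density over all grid hyperplanes, we get
$$\int U\,d\mu\le r\sum_{i=1}^d\sum_{j\in\mathbb Z}\frac1r\,\varphi\Big(\frac{j-p_i}r\Big)\le2dr .$$

*Step 3.* Fix a nontrivial $A$. From $\partial_ru=r\Delta u$ and $\psi''=-1/\psi$ we get
$$\partial_rU=r\Delta U+\frac{\|b\|^2}{rU}.$$
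For $1\le r\le R/2$, let $\lambda_r=\gamma_{0,\sqrt{R^2-r^2}}$. Its density $q$ satisfies $\partial_rq=-r\Delta q$. Put $J(r)=r^{-1}\int U\,d\lambda_r$.

By (11), $\|b\|\le U$, which says that $\Phi^{-1}(u)$ is $(1/r)$-Lipschitz in $p$. The derivatives of $u$ are bounded. So $\partial_rU$, $\nabla U$ and $\Delta U$ grow at most linearly in $p$, and we may differentiate under the integral and integrate by parts. This gives
$$J'(r)=-\frac1{r^2}\int\frac{U^2-\|b\|^2}{U}\,d\lambda_r\le-\frac1{r^2}\int(U-\|b\|)\,d\lambda_r .$$
Integrate in $r$ and then with respect to $\mu$. Since $J\ge0$, (12) yields
$$\int_1^{R/2}\!\!\iint\frac{U-\|b\|}{r}\,d\mu\,d\lambda_r\,\frac{dr}r\le\int J(1)\,d\mu\le2d .$$

*Step 4.* Put $\bar a(p,r)=r^{-1}\int a\,d\mu$. By (11), (12) and the Cauchy–Schwarz inequality,
$$\bar a^2\le16d\int\frac{U-\|b\|}{r}\,d\mu .$$
Hence $\bar a^2\le32d^2$ for $r\ge1$, and
$$\int_1^{R/2}\!\!\int\bar a^2\,d\lambda_r\,\frac{dr}r\le32d^2 .$$
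For $r\le R/2$, the density of $\lambda_r$ is at least $c_dR^{-d}$ on $[0,R]^d$. Also, $\theta_f(w,r_0)\le C_d\,\bar a(p,r)$ whenever $r_0\ge1$, $p\in w+[0,1]^d$ and $r\in[r_0,2r_0]$. Both assertions follow. ∎

## 5. Two rigid configurations

The set of half-spaces is compact under $L^1_{\rm loc}$ convergence of indicator functions. Suppose that $H^n\to H$. If $H$ is nontrivial, the bounding hyperplanes converge. If $H$ is trivial, then $H^n$ agrees with $H$ on any given ball for all large $n$.

**Lemma 3.** *Let $H,H'$ be half-spaces, let $q\in\partial H$, and let $0<\varepsilon\le T$. Then*
$$\operatorname{vol}\big((H\triangle H')\cap B(q,T)\big)\le2(T/\varepsilon)^d\operatorname{vol}\big((H\triangle H')\cap B(q,\varepsilon)\big).$$
*In particular, half-spaces that agree near a boundary point of one of them are equal. Two distinct half-spaces that agree on $\{\alpha\ge s\}$, where $\alpha$ is a nonzero linear form, are both invariant under translation by $\ker\alpha$.*

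*Proof.* Take $q=0$ and $\lambda=\varepsilon/T$. For almost every $v\in H\setminus H'$, we have $\lambda v\in H$ and $-\lambda v\notin H$. If neither of $\pm\lambda v$ were in $H\triangle H'$, then $\lambda v\in H'$ would lie between the points $-\lambda v$ and $v$ of the convex complement of $H'$. This is impossible. The case $v\in H'\setminus H$ follows by complementation.

So for almost every $v\in H\triangle H'$, one of $\pm\lambda v$ is in $H\triangle H'$. This gives the inequality. For the last assertion, neither boundary can meet $\{\alpha>s\}$, so each is empty or parallel to $\ker\alpha$. ∎

A *configuration* in $\mathbb R^d$ is a finite graph with two marked vertices $o,o'$, in which each edge $ij$ is labelled by a closed convex set $D_{ij}\subset\mathbb R^d$. For a family $\mathbf A=(A_j)$ of measurable sets indexed by the vertices, put
$$\operatorname{sep}(\mathbf A)=\operatorname{vol}\big((A_o\triangle A_{o'})\cap B_1\big),\qquad\operatorname{mis}_K(\mathbf A)=\sum_{ij}\operatorname{vol}\big((A_i\triangle A_j)\cap D_{ij}\cap B_K\big).$$
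A family $\mathbf H$ of half-spaces is *compatible* if $H_i$ and $H_j$ agree on $D_{ij}$ for every edge. The configuration is *rigid* if every compatible family has $H_o=H_{o'}$. It is *linearly rigid* if there is $K$ such that $\operatorname{sep}(\mathbf H)\le K\operatorname{mis}_K(\mathbf H)$ for every family of half-spaces.

### The pentagon

Let $\alpha,\beta$ be independent linear forms on $\mathbb R^2$. Let $D$ be a closed convex cone whose interior contains $\{\alpha\ge0,\beta\ge0\}\setminus\{0\}$. Take vertices $0,\dots,4$, with $o=0$ and $o'=4$, and five edges labelled
$$D_{01}=D_{23}=\{\alpha\ge0\},\qquad D_{12}=D_{34}=\{\beta\ge0\},\qquad D_{04}=D .$$

**Lemma 4.** *The pentagon is rigid and linearly rigid.*

*Proof.* Call a line *singular* if it is parallel to $\ker\alpha$ or $\ker\beta$. Every singular line meets the interior of $D$. Every other line meets both $\{\alpha>0\}$ and $\{\beta>0\}$.

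Let $\mathbf H$ be compatible. If some $H_j$ is bounded by a nonsingular line, then Lemma 3, applied along the path $0,1,2,3,4$, shows that all the $H_j$ are equal. Otherwise each of $H_0,H_4$ is trivial or bounded by a singular line. They agree on $D$, so they are equal. This proves rigidity.

Suppose that linear rigidity fails. Then there are families $\mathbf H^n$ with
$$\operatorname{sep}(\mathbf H^n)>n\operatorname{mis}_n(\mathbf H^n).$$
Pass to a subsequence converging to a family $\mathbf H$. It is compatible, so $H_0=H_4=:H$. Since $\operatorname{sep}(\mathbf H^n)>0$, the half-plane $H$ is nontrivial.

Suppose that $ij$ is an edge, that $H_i=H$, and that $\partial H$ contains an interior point $q$ of $D_{ij}$. Choose $q_n\in\partial H_i^n$ converging to $q$. Lemma 3 at $q_n$ gives, for all large $n$,
$$\operatorname{vol}\big((H_i^n\triangle H_j^n)\cap B_1\big)\le C\operatorname{mis}_n(\mathbf H^n),$$
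with $C$ independent of $n$.

If $\partial H$ is singular, apply this to the edge $04$. Otherwise all the $H_j$ equal $H$, and we apply it to the other four edges and add. In both cases $\operatorname{sep}(\mathbf H^n)\le C\operatorname{mis}_n(\mathbf H^n)$, a contradiction. ∎

### The grid

Let $\alpha_1,\dots,\alpha_p,\beta_1,\dots,\beta_q$ be linear forms on $\mathbb R^d$ such that every pair $\alpha_i,\beta_j$ is independent. The vertices are the pairs $(i,j)$ with $0\le i\le p$ and $0\le j\le q$. There are three kinds of edges:

* horizontal edges from $(i-1,j)$ to $(i,j)$, labelled $\{\alpha_i\ge1\}$;
* vertical edges from $(i,j-1)$ to $(i,j)$, labelled $\{\beta_j\ge1\}$;
* one edge from $(p,0)$ to $(0,q)$, labelled $\mathbb R^d$.

Put $o=(0,0)$ and $o'=(p,0)$.

**Lemma 5.** *The grid is rigid.*

*Proof.* Fix a compatible family, and call an edge *active* if its two half-spaces differ. We claim that if one side of an elementary square is active, then the opposite side is active and the other two sides are not.

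By symmetry, let the active side have label $\{\alpha_i\ge1\}$ and half-spaces $H\ne H'$. Let $\tilde H,\tilde H'$ be the half-spaces on the opposite side. They agree with $H,H'$ respectively on $W=\{\beta_j\ge1\}$.

By Lemma 3, $H$ and $H'$ are invariant under $\ker\alpha_i$. Every coset of $\ker\alpha_i$ meets the interior of $W$. So $H\triangle H'$ meets $W$ in positive measure, and hence $\tilde H\ne\tilde H'$. By Lemma 3, these two are also invariant under $\ker\alpha_i$. Invariant half-spaces that agree on $W$ are equal, so $\tilde H=H$ and $\tilde H'=H'$. This proves the claim.

Suppose that $H_{(0,0)}\ne H_{(p,0)}=H_{(0,q)}$. Then some horizontal edge in the bottom row is active, and so is some vertical edge in the left column. By the claim, the first propagates upwards and the second propagates to the right. In the square where they cross, two adjacent sides are active. This contradicts the claim. ∎

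## 6. Averaging over an amenable group

Let $S$ be a group that is amenable as a discrete group. Give it a length function $|\cdot|_S$ that is nonnegative, symmetric and subadditive. Nontrivial elements may have length zero. Suppose that $\sigma:\mathbb Z^d\to S$ satisfies, for some $L\ge1$,
$$|\sigma(v)|_S\le L\|v\|,\qquad|\sigma(u+v)^{-1}\sigma(u)\sigma(v)|_S=0.\tag{13}$$

A *realization at scale $r$* of a configuration is a family $(n_j)$ in $S$ such that
$$\big|\sigma(\lfloor v\rfloor)^{-1}n_i^{-1}n_j\,\sigma(\lfloor v\rfloor)\big|_S\le L\qquad\text{for every edge $ij$ and every }v\in rD_{ij}.$$
In other words, the flats $n_i\sigma(\cdot)$ and $n_j\sigma(\cdot)$ stay within distance $L$ of each other on $rD_{ij}$.

Let $F:S\to L_1$ satisfy $\|F(g)-F(g')\|_1\le|g^{-1}g'|_S$, and put $F_g(v)=F(g\sigma(\lfloor v\rfloor))$. Let $M$ be a right-invariant mean on $S$. The *gap* of a realization at scale $r$ is
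$$M_g\Big[r^{-d-1}\int_{B_r}\|F_{gn_o}(v)-F_{gn_{o'}}(v)\|_1\,dv\Big].$$

**Proposition 6.** *Suppose that a configuration has a realization at each scale $2^k$, $k\ge0$, with gap $\delta_k$.*

*(a) If it is linearly rigid, then $\sum_k\delta_k^2\le C$, where $C$ depends only on $L$ and the configuration.*

*(b) If it is rigid, then $\delta_k\to0$.*

*Proof.* By (13), each $F_g$ is $L$-Lipschitz on $\mathbb Z^d$, and $F_{g\sigma(w)}(v)=F_g(w+v)$ for $w\in\mathbb Z^d$. Put $\Theta(r)=M_g\,\theta_{F_g}(0,r)$. By right invariance, $M_g\,\theta_{F_g}(w,r)^2$ does not depend on $w\in\mathbb Z^d$. It is at least $\Theta(r)^2$. Applying $M$ to Proposition 2, we get
$$\sum_{k\ge0}\Theta(2^k)^2\le C_dL^2.\tag{14}$$

Let $m(A)=\min\{\operatorname{vol}(A\cap B_2),\operatorname{vol}(B_2\setminus A)\}$. Consider the following inequality for all families of half-spaces:
$$\operatorname{sep}(\mathbf H)\le K\operatorname{mis}_K(\mathbf H)+\varepsilon\big(m(H_o)+m(H_{o'})\big).\tag{15}$$
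In case (a), it holds with $\varepsilon=0$ and some $K$.

In case (b), it holds for every $\varepsilon>0$ with some $K=K(\varepsilon)$. To see this, note that if $0<\operatorname{sep}(\mathbf H)<\operatorname{vol}B_1$, then $\partial H_o$ or $\partial H_{o'}$ meets $B_1$. In that case $m(H_o)+m(H_{o'})\ge c_d$. So any counterexample to (15) satisfies
$$\operatorname{sep}(\mathbf H)\ge\min(\varepsilon c_d,\operatorname{vol}B_1),\qquad\operatorname{mis}_K(\mathbf H)\le\operatorname{vol}(B_1)/K .$$
A subsequential limit of counterexamples with $K\to\infty$ would contradict rigidity.

By increasing $K$, we may assume that it is a power of $2$ and at least $2$. Fix $g\in S$ and the realization $(n_j)$ at scale $r=2^k$. For each $(\omega,t)$, let $A_j$ be the level set of $F_{gn_j}$, scaled by $1/r$. Put
$$e_j=\inf_H\operatorname{vol}\big((A_j\triangle H)\cap B_K\big).$$
Apply (15) to half-spaces attaining these infima. The triangle inequality gives
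$$\operatorname{sep}(\mathbf A)\le K\operatorname{mis}_K(\mathbf A)+C_\varepsilon\sum_je_j+\varepsilon\big(m(A_o)+m(A_{o'})\big).\tag{16}$$

We integrate (16) against $\mu/r$. By (10), the left side becomes the expression whose mean is $\delta_k$. By the definition of a realization, the first term on the right contributes at most $C_\varepsilon L/r$. For the second term,
$$r^{-1}\int e_j\,d\mu=K^{d+1}\theta_{F_{gn_j}}(0,Kr).$$
For the third term, we use
$$m(A)\le\frac1{\operatorname{vol}B_2}\iint_{B_2\times B_2}|\mathbf 1_A(v)-\mathbf 1_A(v')|\,dv\,dv',$$
which gives $r^{-1}\int m(A_j)\,d\mu\le C_dL$. Taking the mean over $g$ and using right invariance, we obtain
$$\delta_k\le C_\varepsilon\big(L2^{-k}+\Theta(K2^k)\big)+C_dL\varepsilon .$$
Both assertions now follow from (14). ∎

## 7. Condition (1) is necessary

Let $G$ be triangulable, and let $f:G\to L_1$ be a quasi-isometric embedding. Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$.

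### Step 1: $\mathfrak e=[\mathfrak g,\mathfrak g]$

The nilpotent group $N_0=\exp\mathfrak h$ maps onto $N=G/E$. By lifting shortest words, choose a section $s:N\to N_0$ with $|s(x)|_{N_0}\le C|x|_N$.

For $x,y\in N$, the element $s(x^{-1}y)^{-1}s(x)^{-1}s(y)$ lies in $N_0\cap E$ and has $N_0$-length $O(|x|_N+|y|_N)$. Since $N_0$ is nilpotent, the norm of its logarithm is at most polynomial in $|x|_N+|y|_N$. By (4),
$$c\,d_N(x,y)\le d_G(s(x),s(y))\le C\,d_N(x,y)+C\log(2+|x|_N+|y|_N).$$
So $f\circ s$ induces a bi-Lipschitz embedding of the asymptotic cone of $N$, based at the identity, into an ultrapower of $L_1$.

By Pansu [Pan], this cone is the Carnot group associated with $N$, which is abelian only if $N$ is. Every Carnot group that embeds bi-Lipschitzly into $L_1$ is abelian [EGLNN, Theorem 1.2]. Hence $N$ is abelian, that is, $\mathfrak e=[\mathfrak g,\mathfrak g]$. All of §3.1 is now available.

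### Step 2: passing to sequences

Let $S$ be the group of sequences $g=(g_n)$ in $G$ with $|g_n|=O(n)$, and put $|g|_S=\lim_{\mathcal U}|g_n|/n$. This group is solvable, hence amenable. The formula
$$F(g)=\big[(f(g_n)-f(1))/n\big]_{\mathcal U}$$
defines a map into an ultrapower of $L_1$. After rescaling, it satisfies
$$c\,|g^{-1}g'|_S\le\|F(g)-F(g')\|_1\le|g^{-1}g'|_S.\tag{17}$$

For $v\in\mathfrak a$, put $\hat\sigma(v)=(\sigma(nv))_n$. By (4) and (6), $\hat\sigma$ satisfies (13) on any lattice in any subspace of $\mathfrak a$.

For $0\ne X=\sum_\alpha X_\alpha\in\mathfrak e$ and $t\ge0$, put $\mathbf x(X,t)=(\exp(e^{nt}X))_n\in S$. By (4) and (5),
$$\big|\hat\sigma(v)^{-1}\mathbf x(X,t)\hat\sigma(v)\big|_S\asymp\max_{\alpha:\,X_\alpha\ne0}\big(t-\alpha(v)\big)_+,\tag{18}$$
with constants depending only on $G$.

### Step 3: weight spaces with independent weights commute

Suppose that $\alpha,\beta$ are independent, that $X\in\mathfrak g_\alpha$ and $Y\in\mathfrak g_\beta$, and that $[X,Y]\ne0$. The Baker–Campbell–Hausdorff formula in the nilpotent algebra $\mathfrak e$ gives
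$$e^Xe^Ye^{-X}e^{-Y}=e^Z,\qquad Z=\sum_{1\le i,j\le m}Z_{ij},$$
where $Z_{ij}\in\mathfrak g_{i\alpha+j\beta}$ and $Z_{11}=[X,Y]$. The weights $i\alpha+j\beta$ are distinct.

Choose a plane in $\mathfrak a$ on which $\alpha,\beta$ are independent, and identify it with $\mathbb R^2$. Consider the pentagon with
$$D=\{v:(i\alpha+j\beta)(v)\ge0\text{ for all }1\le i,j\le m\}.$$
Put $x=\mathbf x(X,0)$ and $y=\mathbf x(Y,0)$. By (18), the elements
$$1,\quad x,\quad xy,\quad xyx^{-1},\quad xyx^{-1}y^{-1}=\mathbf x(Z,0)$$
realize the pentagon at every scale, with a fixed constant $L$.

On a fixed proportion of $B_r$ we have $(\alpha+\beta)(v)\le-cr$. Since $Z_{11}\ne0$, (17) and (18) show that the gaps are bounded away from zero for large $r$. This contradicts Lemma 4 and Proposition 6.

### Step 4: the sum is direct

By Step 3, the subalgebra generated by the $\mathfrak g_\alpha$ with $\alpha\in\ell\setminus\{0\}$ commutes with every $\mathfrak g_\beta$ with $\beta\notin\ell$. It is also normalized by $\mathfrak h$. So it is an ideal, and it equals $\mathfrak e_\ell$.

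It follows that $\mathfrak e_\ell\subset\bigoplus_{\alpha\in\ell}\mathfrak g_\alpha$, and that $\mathfrak e_\ell$ commutes with $\mathfrak e'=\sum_{\ell'\ne\ell}\mathfrak e_{\ell'}$. The algebra $\mathfrak e'$ is generated by weight vectors whose weights lie outside $\ell$.

Suppose that the sum $\sum_\ell\mathfrak e_\ell$ is not direct. Then for some $\ell$ there is a nonzero $Z\in\mathfrak e_\ell\cap\mathfrak e'$. Comparing weights shows that $Z\in\mathfrak g_0$. We use the following standard fact.

*Fact.* Let $Z$ belong to a nilpotent Lie algebra generated by a finite set $\mathcal X$. Then there are $X_1,\dots,X_p\in\mathcal X$ and $C$ such that, for every $T\ge1$,
$$\exp(TZ)=\exp(t_1X_1)\cdots\exp(t_pX_p)\qquad\text{for some }|t_i|\le CT .$$

To prove it, lift $Z$ to the free nilpotent Lie algebra on $\mathcal X$ of the same step. By Chow's theorem, some fixed product map of the displayed form sends a bounded set of parameters onto a neighbourhood of the identity. For a large constant $C'$, the dilation by $1/(C'T)$ moves $\exp(TZ)$ into this neighbourhood. Dilating back proves the fact.

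Apply the fact in $\mathfrak e_\ell$ and in $\mathfrak e'$, with the weight vectors above as generators and with $T=e^{nr}$. For every $r\ge1$, we obtain two factorizations in $S$:
$$\mathbf x(Z,r)=x_1\cdots x_p=y_1\cdots y_q .$$
Every $x_i$ commutes with every $y_j$. By (4) and (5),
$$|\hat\sigma(v)^{-1}x_i\hat\sigma(v)|_S\le C(r-\alpha_i(v))_+,\qquad|\hat\sigma(v)^{-1}y_j\hat\sigma(v)|_S\le C(r-\beta_j(v))_+ .$$
Here $p$, $q$, $C$ and the weights $\alpha_i\in\ell\setminus\{0\}$ and $\beta_j\notin\ell$ are independent of $r$.

Identify $\mathfrak a$ with $\mathbb R^d$. The elements $n_{(i,j)}=x_1\cdots x_i\,y_1\cdots y_j$ realize the grid at scale $r$, with $L$ independent of $r$. Since $Z$ has weight zero, (18) gives
$$|\hat\sigma(v)^{-1}\mathbf x(Z,r)\hat\sigma(v)|_S\asymp r\qquad\text{for all }v.$$
By (17), the gaps are bounded away from zero. This contradicts Lemma 5 and Proposition 6(b).

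Steps 1 and 4 give (1), which completes the proof of Theorem A. ∎

## 8. Proof of Theorem B

We first prove that there are $C$ and $k_0$, depending only on $\Lambda$, such that every $1$-Lipschitz map $f:\Lambda\to L_1$ satisfies
$$\sum_{k\ge k_0}\Big(\frac{\kappa_f(2^k)}{2^k}\Big)^2\le C,\tag{19}$$
where
$$\kappa_f(r)=\inf\{\|f(x)-f(y)\|_1:\ r/C\le d_\Lambda(x,y)\le Cr\}.$$

### The inequality for $G$

There is an algebraic homomorphism with finite kernel from $G_0=\mathrm{SL}_3(\Bbbk)$ or $G_0=\mathrm{Sp}_4(\Bbbk)$ to $G$ [Mar, Proposition I.1.6.2]. It is a quasi-isometric embedding. Indeed, by the Cartan decomposition it suffices to check this on a maximal split torus of $G_0$. There, an element of large word length $n$ has an eigenvalue of absolute value at least $e^{cn}$ in a faithful representation of $G$. So we may assume that $G=G_0$.

Let $S$ be the standard Borel subgroup, with the length function of $G$. It is solvable. Let $\alpha,\beta$ be the simple roots, with $\alpha$ short in the case of $\mathrm{Sp}_4$. Write $x_\gamma(t)$ for the root elements. Put $x=x_\alpha(1)$, $y=x_\beta(1)$ and $z=xyx^{-1}y^{-1}$. Chevalley's commutator formula gives
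$$z=x_{\alpha+\beta}(\pm1)\ \text{ in }\mathrm{SL}_3,\qquad z=x_{\alpha+\beta}(\pm1)\,x_{2\alpha+\beta}(\pm1)\ \text{ in }\mathrm{Sp}_4 .$$

Fix $\varpi\in\Bbbk^\times$ of absolute value less than $1$. Identify the cocharacter lattice with $\mathbb Z^2$, and put $\sigma(v)=v(\varpi)^{-1}$. This is a homomorphism, so it satisfies (13). Moreover,
$$\sigma(v)^{-1}x_\gamma(t)\sigma(v)=x_\gamma(\varpi^{\gamma(v)}t).$$
Hence $1,x,xy,xyx^{-1},z$ realize the pentagon at every scale, with $D=\{\alpha+\beta\ge0,\ 2\alpha+\beta\ge0\}$.

On a fixed proportion of $B_r$ we have $(\alpha+\beta)(v)\le-cr$. For such $v$ and large $r$, the matrix $\sigma(\lfloor v\rfloor)^{-1}z\,\sigma(\lfloor v\rfloor)$ has an entry of absolute value at least $e^{c'r}$. Its word length is also $O(r)$, so it is comparable to $r$. For large $r$, the gap of $f|_S$ at scale $r$ is therefore at least $c\,\kappa_f(r)/r$. Lemma 4 and Proposition 6(a) give (19).

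### The inequality for a lattice

Let $\Gamma<G$ be a lattice. We use two known facts.

* The metrics $d_\Gamma$ and $d_G$ are bi-Lipschitz equivalent on $\Gamma$ [LMR].
* There is a Borel fundamental domain $\mathcal D$, with $G=\bigsqcup_{\gamma\in\Gamma}\gamma\mathcal D$, on which the word length of $G$ is integrable. It is even exponentially integrable [dlS].

Normalize Haar measure so that $\mathcal D$ has measure $1$, and put $C_1=\int_{\mathcal D}|h|\,dh$. For $g\in G$, define $[g]\in\Gamma$ by $g\in[g]\mathcal D$. Right translation preserves the measure on $\Gamma\backslash G$, so
$$\int_{\mathcal D}d_G(hg,[hg])\,dh=C_1\qquad\text{for every }g\in G.$$

Given a $1$-Lipschitz map $f:\Gamma\to L_1$, define $F:G\to L_1(\mathcal D;L_1)$ by $F(g)(h)=f([hg])$. Then
$$\|F(g)-F(g')\|_1\le C\big(d_G(g,g')+2C_1\big).$$
So $F$ is Lipschitz for the word metric, with a constant independent of $f$. By Markov's inequality, for at least half of all $h\in\mathcal D$,
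$$\big|d_G([hg],[hg'])-d_G(g,g')\big|\le4C_1 .$$
Hence $\kappa_F(r)\ge\frac12\kappa_f(r)$ for large $r$, provided the constant in the definition of $\kappa_f$ is large enough. So (19) for $G$ implies (19) for $\Gamma$.

### Deduction of (a) and (b)

Inequality (19) immediately shows that (2) is necessary.

For the rest, recall that symmetric spaces of noncompact type and Euclidean buildings have finite Nagata dimension [LSc]. The group $\Lambda$ embeds quasi-isometrically into such a space. Hence there are $m$ and $C_2$ with the following property. For every $r\ge1$, the group $\Lambda$ has a cover by nonempty sets $V_i$ of diameter at most $C_2r$, such that each ball of radius $2r$ meets at most $m$ of them. Put
$$\chi_i(x)=\min\big\{1,\ (2-d_\Lambda(x,V_i)/r)_+\big\}.$$
These functions are $(1/r)$-Lipschitz, and at most $m$ of them are nonzero at any point.

*Upper bounds.* We recall the standard construction. The map $\phi_r=(r\chi_i)_i$ into $\ell_2$ is $\sqrt{2m}$-Lipschitz. It satisfies $\|\phi_r(x)-\phi_r(y)\|_2\ge r$ whenever $d_\Lambda(x,y)>(C_2+4)r$. Put $C_3=2(C_2+4)$. If (2) holds, then
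$$x\longmapsto\rho(C_3)\mathbf 1_{\{x\}}\ \oplus\ \bigoplus_{k\ge0}\frac{\rho(C_32^k)}{2^k}\big(\phi_{2^k}(x)-\phi_{2^k}(1)\big)$$
is a Lipschitz map into Hilbert space with the lower bound required in (a). Using weight $1$ throughout, and only the scales $2^k\le R$, embeds the ball of radius $R$ with distortion $O(\sqrt{\log R})$.

*Lower bound for balls.* Let $R$ be large. Let $f$ be a $1$-Lipschitz map into $L_1$ from the ball of radius $R$ about $1$, with $f(1)=0$ and $\|f(x)-f(y)\|_1\ge d_\Lambda(x,y)/D$. Take the cover at scale $r=R/(C_2+2)$, and choose $g_i\in V_i$. The function $\chi_i$ is supported within distance $R$ of $g_i$, so
$$F(x)=\big(\chi_i(x)f(g_i^{-1}x)\big)_i\in\ell_1(L_1)$$
is defined on all of $\Lambda$.

Each coordinate is $(1+R/r)$-Lipschitz, so $F$ is $2m(C_2+3)$-Lipschitz. If $x\in V_i$ and $d_\Lambda(x,y)\le r$, then $\chi_i(x)=\chi_i(y)=1$, and so $\|F(x)-F(y)\|_1\ge d_\Lambda(x,y)/D$. Applying (19) to a multiple of $F$ gives $(\log R)/D^2\le C$. This proves (b). ∎

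## References

[BaL] D. Bakry, M. Ledoux, *Lévy–Gromov's isoperimetric inequality for an infinite dimensional diffusion generator*, Invent. Math. 123 (1996).

[BeL] Y. Benyamini, J. Lindenstrauss, *Geometric Nonlinear Functional Analysis*, Vol. 1, AMS, 2000.

[BDS] S. Buyalo, A. Dranishnikov, V. Schroeder, *Embedding of hyperbolic groups into products of binary trees*, Invent. Math. 169 (2007).

[BS] S. Buyalo, V. Schroeder, *Embedding of hyperbolic spaces in the product of trees*, Geom. Dedicata 113 (2005).

[CK1] J. Cheeger, B. Kleiner, *Differentiating maps into $L^1$, and the geometry of BV functions*, Ann. of Math. 171 (2010).

[CK2] J. Cheeger, B. Kleiner, *Metric differentiation, monotonicity and maps to $L^1$*, Invent. Math. 182 (2010).

[CK3] J. Cheeger, B. Kleiner, *Realization of metric spaces as inverse limits, and bilipschitz embedding in $L_1$*, Geom. Funct. Anal. 23 (2013).

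[Cor] Y. de Cornulier, *Dimension of asymptotic cones of Lie groups*, J. Topol. 1 (2008).

[dlS] M. de la Salle, *Strong property (T) for higher-rank lattices*, Acta Math. 223 (2019).

[EGLNN] S. Eriksson-Bique, C. Gartland, E. Le Donne, L. Naples, S. Nicolussi-Golo, *Nilpotent groups and biLipschitz embeddings into $L^1$*, Int. Math. Res. Not. (2023); arXiv:2112.11402.

[Gal] Ś. Gal, *Asymptotic dimension and uniform embeddings*, Groups Geom. Dyn. 2 (2008).

[GKL] A. Gupta, R. Krauthgamer, J. R. Lee, *Bounded geometries, fractals, and low-distortion embeddings*, FOCS 2003.

[GVZ] C. Gartland, I. Vergara, T. Zheng, *$L_1$ actions and embeddings of Property A spaces*, arXiv:2606.17346.

[Hae] T. Haettel, *Higher rank lattices are not coarse median*, Algebr. Geom. Topol. 16 (2016).

[Hum] D. Hume, *Embedding mapping class groups into a finite product of trees*, Groups Geom. Dyn. 11 (2017).

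[LMR] A. Lubotzky, S. Mozes, M. S. Raghunathan, *The word and Riemannian metrics on lattices of semisimple groups*, Publ. Math. IHÉS 91 (2000).

[LN] J. R. Lee, A. Naor, *Extending Lipschitz functions via random metric partitions*, Invent. Math. 160 (2005).

[LR] J. R. Lee, P. Raghavendra, *Coarse differentiation and multi-flows in planar graphs*, Discrete Comput. Geom. 43 (2010).

[LSc] U. Lang, T. Schlichenmaier, *Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions*, Int. Math. Res. Not. (2005).

[LSi] J. R. Lee, A. Sidiropoulos, *Near-optimal distortion bounds for embedding doubling spaces into $L_1$*, STOC 2011.

[Mar] G. A. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.

[Osi] D. Osin, *Exponential radicals of solvable Lie groups*, J. Algebra 248 (2002).

[Pan] P. Pansu, *Croissance des boules et des géodésiques fermées dans les nilvariétés*, Ergodic Theory Dynam. Systems 3 (1983).

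[Rag] M. S. Raghunathan, *Discrete Subgroups of Lie Groups*, Springer, 1972.

[Sid] A. Sidiropoulos, *Non-positive curvature, and the planar embedding conjecture*, FOCS 2013; arXiv:1304.7512.

[Tes] R. Tessera, *Asymptotic isoperimetry on groups and uniform embeddings into Banach spaces*, Comment. Math. Helv. 86 (2011); arXiv:math/0603138.
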